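\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\area}{\operatorname{area}}

\title{The growth of simple closed geodesics\\ on convex polyhedra in Lobachevsky space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\it Abstract}.
We prove that almost every convex polyhedron in Lobachevsky space either has finitely many simple closed geodesics, or has asymptotically $cL^d$ of them of length at most $L$, where $c>0$ and $d\ge2$ is an integer. The same holds for hyperbolic cone surfaces of any genus with cone angles less than $2\pi$. Unlike the exponent in Mirzakhani's theorem, $d$ depends on the metric, and every integer $d\ge 2$ occurs. For every convex polyhedron we bound the growth in terms of the curvatures of the vertices. We also construct exceptional polyhedra on which the growth is logarithmic or has no exponent.

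\section{Introduction}

A closed geodesic is simple if it is an embedded curve. On convex polyhedra in Euclidean space such geodesics are rare. G.~Galperin showed that most polyhedra have none \cite{Ga}. V.~Protasov proved that a tetrahedron has infinitely many types of simple closed geodesics exactly when its faces are congruent \cite{Pr}. A.~Akopyan and A.~Petrunin showed that no other convex surface has arbitrarily long ones \cite{AP}.

On a complete hyperbolic surface of genus $g$ with $n$ cusps, every essential simple closed curve is isotopic to a geodesic. The number of these geodesics of length at most $L$ was studied by I.~Rivin \cite{Ri}. M.~Mirzakhani proved that it is asymptotic to $cL^{6g-6+2n}$ \cite{Mi}.

A convex polyhedron in Lobachevsky space combines the two situations, since its faces have negative curvature and its vertices have positive curvature. A.~Borisenko and D.~Sukhorebska classified the simple closed geodesics on a regular tetrahedron and obtained a quadratic estimate for their number \cite{BS}. Borisenko extended the existence statement to tetrahedra with plane angles at most $\pi/4$ \cite{Bo}; see also the survey \cite{Su}.

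In these cases the total angle at each vertex is less than $\pi$. Under this condition S.~P.~Tan, Y.~L.~Wong and Y.~Zhang showed that every essential simple closed curve on a hyperbolic cone surface is isotopic to a geodesic \cite{TWZ}. They also noted that Mirzakhani's asymptotic should carry over \cite{TWZ2}. Once an angle exceeds $\pi$, a curve pulled tight may be caught by a vertex. Theorems that count isotopy classes by their minimal length, such as those of \cite{EPS}, then no longer count geodesics.

Our purpose is to find the growth law without the restriction on the angles. Fix a triangulation of a closed oriented surface of genus $g$ with $n$ vertices and $E=6g-6+3n$ edges. Let $\M\subset\R^E$ be the open set of edge lengths for which the surface glued from hyperbolic triangles has total angle less than $2\pi$ at every vertex. For $g=0$ these surfaces are convex polyhedra in Lobachevsky space, and every convex polyhedron arises from some triangulation. Let $N(L,X)$ be the number of simple closed geodesics of length at most $L$ on $X$.

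\begin{theorem}\label{T1}
There is a closed set $Z\subset\M$ of Hausdorff dimension at most $E-1$ with the following property. Every $X\in\M\setminus Z$ either has finitely many simple closed geodesics, or satisfies
$$
N(L,X)\sim c(X)L^{d(X)},\qquad L\to+\infty,
$$
where $c(X)>0$ and $d(X)$ is an integer with $2\le d(X)\le 6g-6+2n$.

Up to isotopy, the simple closed geodesics of $X$ are exactly the connected curves carried with positive weights by a finite list of train tracks. One list serves a whole component of $\M\setminus Z$, and $d(X)$ is constant on that component.
\end{theorem}

In particular, $Z$ is nowhere dense and has measure zero. The upper bounds in the next theorem have no exceptional set. The {\it curvature} of a vertex is $2\pi$ minus its total angle. Call a set of vertices {\it heavy} if the sum of their curvatures is at least $\pi$.

\begin{theorem}\label{T2}
Let $X$ be any convex polyhedron in Lobachevsky space with $n$ vertices, of which $n_+$ have total angle greater than $\pi$.

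\textup{(a)} If there are no four disjoint heavy sets, then $X$ has finitely many simple closed geodesics.

\textup{(b)} Otherwise $N(L,X)=O(L^D)$, where
$$
D=\max\,(2m+b-6)\le 2n-6-n_+ .
$$
The maximum is over all families of $m\ge4$ disjoint heavy sets, and $b$ is the number of vertices outside these sets.

\textup{(c)} For all $n\ge 4$ and $0\le n_+\le n-4$ there is a nonempty open set of such polyhedra with $N(L,X)\sim c(X)L^{2n-6-n_+}$, $c(X)>0$. Thus every integer $d\ge2$, even or odd, occurs as an exponent.
\end{theorem}

For example, take the regular tetrahedron, octahedron, cube, icosahedron and dodecahedron. When the total angle at a vertex is less than $\pi$, the exponents are $2,6,10,18,34$ (Corollary \ref{small}). When it is greater than $\pi$, the octahedron has only finitely many simple closed geodesics, and the last three have $O(L^2)$, $O(L^6)$ and $O(L^{14})$ of length at most $L$.

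The set $Z$ cannot be omitted from Theorem \ref{T1}.

\begin{theorem}\label{T3}
For every irrational $s$ there is a convex polyhedron $X$ with five vertices in Lobachevsky space with the following property. Up to finitely many exceptions, its simple closed geodesics correspond bijectively to the convergents and intermediate fractions of $s$, and their lengths are comparable to the denominators.

If $s$ is the golden ratio, then $N(L,X)\asymp\ln L$. For a suitable $s$, the quotient $\ln N(L,X)/\ln L$ has lower limit $0$ and upper limit $1$.
\end{theorem}

The key estimate of \cite{BS} keeps simple closed geodesics away from the vertices. For angles greater than $\pi$ there is no local reason for such an estimate. In Section 4 we prove that it nevertheless holds outside $Z$. For this we combine a deformation of the metric along the geodesic with the polynomial bound of J.~Birman and C.~Series \cite{BiS}.

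The problem then becomes that of counting connected curves on train tracks which need not be maximal. In Section 5 we reduce it to an equidistribution theorem of V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich \cite{DGZZ}. V.~He has used the same theorem to obtain lower bounds on nonpositively curved surfaces \cite{He}. Theorem \ref{T3} relies on McShane's gaps \cite{Mc}, in the form given in \cite{TWZ}.

\section{Definitions}

Let $S$ be the triangulated surface and $V$ its set of vertices. The faces of $X\in\M$ have curvature $-1$. We write $\theta_p$ for the total angle at $p\in V$ and $\omega_p=2\pi-\theta_p>0$ for its curvature.

If $g=0$, then by Alexandrov's theorem \cite{Al} the surface $X$ bounds a unique convex polyhedron in Lobachevsky space, possibly a doubly covered polygon. For $n\ge4$ the doubly covered polygons depend on $2n-3<E$ parameters, so they do not affect statements about open sets.

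A {\it geodesic} is a locally shortest curve. It avoids $V$ and is {\it normal}: it crosses the edges transversally, and each of its segments in a triangle joins two different sides. The {\it itinerary} of a normal curve is the corresponding path in the graph dual to the triangulation. The itinerary of a closed curve is regarded as bi-infinite and periodic. A {\it $T$-word} is a piece of an itinerary consisting of $2T+1$ consecutive crossings. We read the words of a curve in both directions.

Laying out the triangles of an itinerary one after another in the hyperbolic plane gives its {\it development}. A geodesic develops to a line which crosses all the successive edges.

A simple closed curve in $S\setminus V$ is {\it essential} if it does not bound a disc with at most one vertex. By the Gauss--Bonnet theorem, simple closed geodesics are essential. Isotopies are taken in $S\setminus V$. Every essential simple closed curve is isotopic to a normal one, and the isotopy class and the itinerary determine each other.

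Let $\delta(X)$ be the infimum of the distances from $V$ to the simple closed geodesics of $X$. If there are none, put $\delta(X)=\infty$. We define
\begin{equation}\label{Z}
Z=\{X\in\M:\ \delta(X_j)\to0\text{ for some sequence }X_j\to X\}.
\end{equation}
Constant sequences are allowed. The set $Z$ is closed in $\M$.

The letters $c,C$ denote positive constants, which may change from line to line. In Sections 3 and 4 they are uniform on compact subsets of $\M$.

\section{Properties of geodesics with a given itinerary}

\begin{lemma}\label{basic}
\textup{(a)} If a geodesic arc of length $l$ crosses the edges $k$ times, then $cl-1\le k\le C(l+1)$.

\textup{(b)} If two geodesics have a common $T$-word, then their lines in its development are $Ce^{-cT}$-close, together with their directions, near the middle edge.

\textup{(c)} A closed geodesic is determined by its itinerary. It is simple if this is the itinerary of a simple closed curve.
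\end{lemma}

\begin{proof}
(a) The triangles have bounded diameter, which gives the first inequality. Consider three consecutive edges of the development. Either they have a common vertex, or the first and third are disjoint and at distance at least $c$. Consecutive edges with a common vertex which are crossed by one line span an angle less than $\pi$, so their number is bounded. This gives the second inequality.

(b) Both lines cross the first and last edges of the word. These edges have bounded length and lie at distance at least $cT-C$ on either side of the middle edge. The claim follows from the exponential divergence of lines in the hyperbolic plane.

(c) Uniqueness follows from (b). Suppose the geodesic crosses itself. Then two of its lifts to the universal cover of $S\setminus V$ cross. The dual graph of this cover is a tree, and the two lifts share a finite chain of triangles. In the development of this chain they are straight, so they cross exactly once. Hence their ends are linked, which is impossible for the itinerary of a simple curve.
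\end{proof}

The next lemma is a form of the classical shadowing argument.

\begin{lemma}\label{shadow}
For a compact set $K\subset\M$ and $\delta>0$ there are $T$ and $\varepsilon>0$ with the following property. Let $X\in K$, and let $\beta$ be a simple closed normal curve. Suppose each $T$-word of $\beta$ occurs in a geodesic of $X$ at distance at least $\delta$ from $V$. Then $\beta$ is isotopic to a simple closed geodesic on every $X'$ with $|X'-X|<\varepsilon$.
\end{lemma}

\begin{proof}
Here the constants also depend on $\delta$. A geodesic at distance at least $\delta$ from $V$ crosses the edges at angles at least $c$, since otherwise it would follow an edge almost to its end. Its segments between crossings have length at least $c$.

Develop the itinerary of $\beta$ on $X$. For each $j$ take a geodesic realizing the $T$-word centred at the $j$-th edge, and let $z_j$ be its point on this edge. By Lemma \ref{basic}(b), the broken line with vertices $z_j$ turns by $O(e^{-cT})$ at each vertex. Transfer the points $z_j$ to $X'$, keeping the ratios in which they divide the edges. The turning angles are now at most $\eta=C(e^{-cT}+\varepsilon)$, and the sides have lengths in $[c,C]$.

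For small $\eta$, such a broken line lies within $C\eta$ of a unique line. This line crosses the $j$-th edge near $z_j$ for every $j$. It is invariant under the period of the development, so it gives a closed geodesic. This geodesic is simple by Lemma \ref{basic}(c).
\end{proof}

We also need to follow a line after it has moved across a vertex. Let $\mathbf a$ be a bi-infinite itinerary with a marked triangle and a marked vertex $p$ of this triangle. Develop it in the upper half-plane, with $p=i$ and a fixed direction for one side of the marked triangle at $p$. Suppose the midpoints of the successive edges converge in the two directions to $x^+$ and $x^-$. We put
$$
F_{\mathbf a}(X)=\frac{1+x^+x^-}{x^+-x^-}.
$$
This is the hyperbolic sine of the signed distance from $p$ to the line $x^-x^+$. It is positive when $p$ lies on the left.

\begin{lemma}\label{analytic}
Every point of $\M$ has a neighbourhood $U$ with the following property. If $\mathbf a$ is a marked itinerary of a geodesic on some $X'\in U$, then $F_{\mathbf a}$ is defined on all of $U$, and $\|F_{\mathbf a}\|_{C^2(U)}\le C$. If two such itineraries $\mathbf a,\mathbf b$ agree for $T$ steps on both sides of the mark, then
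$$
\|F_{\mathbf a}-F_{\mathbf b}\|_{C^2(U)}\le Ce^{-cT}.
$$
\end{lemma}

\begin{proof}
Attach a frame to the midpoint of each edge. The transitions between consecutive frames form a finite list of M\"obius maps, analytic in $X$. Extend them holomorphically to a small ball $U_{\mathbb C}\subset\mathbb C^E$ about the given point.

On the forward ray of the geodesic of $X'$, choose crossings at successive distances in $[2,C]$. At each of them use the coordinate in which the geodesic is the imaginary axis, directed towards $0$, and the crossing is $i$. This coordinate differs from that of the edge frame by a bounded isometry, which we keep fixed as $X$ varies.

For $X=X'$, the transition from each of these coordinates to the previous one is $z\mapsto e^{-s}z$ with $2\le s\le C$. Fix a large $\varrho$. If $U_{\mathbb C}$ is small, then for all $X\in U_{\mathbb C}$ each transition maps the disc $|z|\le\varrho$ into the disc $|z|\le\varrho/2$, with derivative at most $1/2$ in modulus. The larger disc also contains the midpoints of the edges up to the next chosen crossing.

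Hence the midpoints converge at a uniform exponential rate to a holomorphic function $x^+(X)$, which is close to $x^+(X')$ in the spherical metric. The same holds for $x^-$. The points $x^\pm(X')$ are at spherical distance at least $c$, so $F_{\mathbf a}$ is holomorphic and uniformly bounded on $U_{\mathbb C}$.

For $\mathbf a$ and $\mathbf b$ the midpoints of the edges with indices $\pm T$ coincide. Therefore $|F_{\mathbf a}-F_{\mathbf b}|\le Ce^{-cT}$ on $U_{\mathbb C}$. Cauchy's estimates on a smaller ball complete the proof.
\end{proof}

\section{The distance from simple closed geodesics to the vertices}

The following lemma gives a first-order change of the metric that separates a geodesic from a nearby vertex. Geometrically, we insert a thin wedge which starts at the vertex and narrows along the geodesic. A simple geodesic does not cross this wedge.

\begin{lemma}\label{transv}
Let $X$ range over a compact subset of $\M$. There are $h_0,c_0>0$ with the following property. Let a simple closed geodesic $\gamma$ have distance $h<h_0$ from $V$, attained at $z\in\gamma$ and $p\in V$. Let $\mathbf a$ be its itinerary, marked at $p$ and at the triangle containing the segment $zp$. Then $|\nabla F_{\mathbf a}(X)|\ge c_0$.
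\end{lemma}

\begin{proof}
Let $\eta$ be the segment from $z$ to $p$. It is perpendicular to $\gamma$ and meets $\gamma$ only at $z$. Parametrize $\gamma$ by arc length, with $\gamma(0)=z$ and $p$ on the left. Let $\nu$ be the left unit normal, extended parallel along $\eta$. The length $\ell$ of $\gamma$ is at least $c$, by Lemma \ref{basic}(a) applied to its iterates.

1. {\it The deformation.} Fix a large number $m$, and let $\sigma$ be a path made of three pieces. The first goes from $p$ almost to $\gamma$, just on the forward side of $\eta$. The second follows $\gamma$ for length $m$, just on its left. The third runs inside one triangle to a vertex. Since $\gamma$ is simple, only the third piece can meet $\gamma$.

In the development along $\sigma$, let $\xi$ be the parabolic Killing field which fixes the forward end of $\gamma$ and satisfies
$$
\xi(\gamma(s))=e^{-s}\nu(s).
$$
On the third piece, $\xi$ and its covariant derivative are $O(e^{-m})$.

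Let $\rho:\pi_1(S\setminus V,z)\to PSL_2(\R)$ be the holonomy of $X$. For a loop $\beta$, let $u(\beta)$ be the sum, over its crossings with $\sigma$, of the fields $\pm\xi$ continued back along $\beta$ to $z$. The sign is plus for a crossing from the right of $\sigma$ to its left. Then $u$ is a cocycle. The group is free, so there is a family of representations $\rho_t$ with $\rho_0=\rho$ and $\dot\rho_0(\beta)\rho(\beta)^{-1}=u(\beta)$.

The holonomies around the vertices are nontrivial rotations, so their centres depend smoothly on $t$. Joining these centres by geodesic segments gives new triangles, and hence a surface $X_t\in\M$ with holonomy $\rho_t$. The path $\sigma$ crosses $O(m)$ edges. Therefore $|\dot X_0|\le C(m)$, with a bound independent of $\gamma$.

2. {\it The motion of the line.} Let $\gamma$ cross the third piece at times $s_j\in(0,\ell)$. By Lemma \ref{basic}(a), a unit interval contains a bounded number of these times. The normal component of $u(\gamma)$ along the developed line is
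$$
u^\perp(s)=\sum_j\big(a_je^{s-s_j}+b_je^{s_j-s}\big),\qquad |a_j|+|b_j|\le Ce^{-m}.
$$
The normal velocity $J$ of the axis of $\rho_t(\gamma)$ is a linear combination of $e^s$ and $e^{-s}$, and it satisfies $J(s)=J(s-\ell)+u^\perp(s)$. Hence
\begin{equation}\label{axis}
J(0)=\frac1{1-e^{-\ell}}\sum_j\big(a_je^{-s_j}-b_je^{s_j-\ell}\big)=O(e^{-m}).
\end{equation}

3. {\it The motion of the vertex.} Let $\beta$ go along $\eta$, turn once counterclockwise about $p$, and return. Its holonomy is the rotation $R$ about $p$ by $\theta_p$. Let $v$ be the sum of the contributions of the crossings on $\eta$. Then
$$
u(\beta)=v+\xi+\xi'-\operatorname{Ad}_Rv .
$$
Here $\xi$ comes from the first piece of $\sigma$, and $\xi'=O(e^{-m})$ is present only if the third piece ends at $p$. Differentiating the equation for the fixed point of $\rho_t(\beta)$, we get
$$
\dot p=v(p)+(1-R)^{-1}\big(\xi(p)+\xi'(p)\big).
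$$

The segment $\eta$ crosses the second piece once for each $k\ge1$ with $k\ell<m$, always from right to left. The tangential component of a Killing field is constant along a geodesic. So the $k$-th crossing contributes $e^{-k\ell}>0$ to $\langle v(p),\nu\rangle$. The third piece contributes $O(e^{-m})$. Finally, $\xi(p)=\nu+O(h)$ and
$$
\operatorname{Re}\frac1{1-e^{i\theta_p}}=\frac12 .
$$
Together with (\ref{axis}), this shows that the derivative of the distance from $p$ to the axis is
$$
\langle\dot p,\nu\rangle-J(0)\ge\frac12-Ch-Ce^{-m},
$$
where $C$ does not depend on $m$. Choose $m$ and $h_0$ so that the right side exceeds $1/4$. The lemma follows with $c_0=1/(4C(m))$.
\end{proof}

\begin{lemma}\label{dimZ}
The set $Z$ has Hausdorff dimension at most $E-1$.
\end{lemma}

\begin{proof}
We use the observation of Birman and Series \cite{BiS} that only $O(T^C)$ different $T$-words occur in simple closed normal curves. Indeed, a simple normal arc or closed curve is determined by the numbers of its segments in the corners of the triangles and by the positions of its ends, or its starting point, among the crossings.

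Take a ball $U$ as in Lemma \ref{analytic}. For each marked $T$-word which occurs in a simple closed geodesic on a surface of $U$, choose the itinerary $\mathbf b$ of one such geodesic.

Let $X\in Z\cap U$. By (\ref{Z}), there are $X'\in U$ with $|X'-X|<e^{-T}$ and a simple closed geodesic on $X'$ at distance less than $e^{-T}$ from $V$. Apply Lemmas \ref{transv} and \ref{analytic} to its itinerary. For large $T$, one of the chosen itineraries satisfies
$$
|F_{\mathbf b}(X)|\le r:=Ce^{-cT},\qquad |\nabla F_{\mathbf b}(X)|\ge c_0/2 .
$$
The $C^2$-norms are uniformly bounded. By the implicit function theorem, the set defined by these two inequalities is covered by $O(r^{-(E-1)})$ balls of radius $r$. Thus $Z\cap U$ is covered by $O(|\ln r|^Cr^{-(E-1)})$ such balls, and the lemma follows.
\end{proof}

\section{Simple closed curves on train tracks}

We recall some standard notions \cite{PH}. Our train tracks have trivalent switches, and a circle is allowed as a track. Let $W(\tau)$ be the cone of positive weights on a track $\tau$ which satisfy the switch conditions. We consider only tracks for which this cone is nonempty, and we write $d(\tau)$ for its dimension.

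For $w\in W(\tau)$, replace each branch by a band whose width is its weight. This gives a surface $B=B(\tau,w)$, foliated along the bands by {\it leaves} and across them by {\it ties}. Each switch gives a {\it cusp} on $\partial B$. The leaf which issues from a cusp into $B$ is a {\it separatrix}. If it ends at a cusp, it is a {\it connection}.

If $\tau$ is connected and has $k$ cusps, then $\chi(B)=-k/2$ and
\begin{equation}\label{dim}
d(\tau)=\begin{cases}k/2+1&\text{if $\tau$ is orientable},\\ k/2&\text{otherwise}.\end{cases}
\end{equation}
An integer weight defines a system of disjoint simple closed curves. We call the weight {\it connected} if this system is a single curve, and we call that curve a {\it curve of $\tau$}.

Cutting $B$ along initial pieces of the separatrices is a sequence of shifts and splittings. Each splitting is left, right or central, according to the sign of a linear form in $w$. Thus cutting to a fixed combinatorial depth partitions $W(\tau)$ into the cones of finitely many new tracks. Integer weights, and the curves they define, are preserved. A central splitting cuts a connection and reduces the number of cusps.

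Call a track {\it free} if it is connected, has a cusp, and almost every $w\in W(\tau)$ has no connection. The next lemma allows us to reach free tracks in finitely many steps.

\begin{lemma}\label{persistent}
Suppose a path in $\tau$ is followed by a connection for a set of weights of positive measure in $W(\tau)$. Then it crosses every tie at most twice.
\end{lemma}

\begin{proof}
Let $\widehat B\to B$ be the double cover on which the leaves are oriented. The solutions of the switch conditions form the anti-invariant part of $H_1(\widehat B;\R)$. Orient the two lifts $\sigma_1,\sigma_2$ of the connection along the leaves. Then $\sigma_1+\sigma_2$ is an anti-invariant class in $H_1(\widehat B,\partial\widehat B;\R)$.

A connection crosses no leaves. So this class has zero intersection with every weight in the given set, and these weights span the anti-invariant part. By symmetry it also has zero intersection with the invariant part. By Lefschetz duality, the class is zero.

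Consequently there is a locally constant function on $\widehat B\setminus(\sigma_1\cup\sigma_2)$ which increases by $1$ whenever one crosses $\sigma_1$ or $\sigma_2$ from right to left. Two disjoint arcs cut a connected surface into at most three parts. Hence the function takes at most three values on each component of $\widehat B$. A lifted tie crosses all leaves in the same direction, so it meets $\sigma_1\cup\sigma_2$ at most twice.
\end{proof}

\begin{lemma}\label{family}
For every $T$ there is a finite family $\mathcal F_T$ of tracks in $S\setminus V$ with the following properties.

\textup{(a)} Each track is a circle or is free.

\textup{(b)} The isotopy classes of essential simple closed curves correspond bijectively to the connected weights on these tracks.

\textup{(c)} Leaves through the same tie have the same itinerary for $T+1$ steps in both directions. All positive weights on a given track give the same set of $T$-words.

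\textup{(d)} A complementary disc with at most two cusps contains a point of $V$.
\end{lemma}

\begin{proof}
Consider the track with one branch across each edge and one branch in each corner of each triangle. An essential simple closed normal curve misses at least one corner at every vertex. It defines a positive integer weight on exactly one subtrack. Start with the subtracks which miss a corner at every vertex.

Define the index of a complementary region in $S\setminus V$ as its Euler characteristic minus half its number of cusps. The central part of a triangle has index $-1/2$, and the punctured disc around a vertex has index $0$. Indices add when branches are deleted or connections are cut. Each region of our subtracks contains the central part of a triangle, so it has negative index. This gives (d), now and after all further cuts.

Cut every separatrix until it ends or has crossed $T+2$ edges. If two leaves part in some triangle, then the separatrix from the cusp between them runs back between them. Hence leaves through one tie of the cut surface cannot part within $T+1$ steps. By induction on the number of branches, every smooth path through this tie has the same itinerary for these steps. So the words do not depend on the weight. This gives (c), which also persists under further cuts.

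Discard the disconnected tracks, since they have no connected weights. On each remaining track with cusps, cut every separatrix until it ends or has crossed some tie three times. A resulting track with the same number of cusps has an open cone in the old one. It is free by Lemma \ref{persistent}, because there are only countably many paths between cusps. For the resulting tracks with fewer cusps, repeat this step. The process terminates.
\end{proof}

Consider now flat surfaces glued from polygons by translations and half-turns, with a nonempty set of singular points. Cone angles $\pi$ and marked regular points are allowed. Surfaces of a given type form a stratum, with local coordinates given by the periods of saddle connections. Call a surface {\it integral} if all its saddle connections have integer coordinates. Such a surface is tiled by unit squares, which form vertical bands of width one.

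\begin{lemma}\label{dgzz}\textnormal{(Delecroix, Goujard, Zograf, Zorich \cite[Section 4]{DGZZ})}
Let a connected component of a stratum contain an integral surface with a single vertical band. Then there is $\kappa>0$ such that, for every box $\Pi$ in its period coordinates, the proportion of surfaces with a single vertical band among the integral surfaces in $L\Pi$ tends to $\kappa$ as $L\to\infty$.
\end{lemma}

Several conventions for the integer lattice are in use, so we recall why the argument applies to ours. Let $d$ be the complex dimension. The rescaled counting measures are asymptotically bounded by the Masur--Veech measure, and they are invariant under the integer vertical shear. By the theorems of Masur, Veech and Moore, this shear is ergodic on each level of the area. So every limit measure has a density which depends only on the area.

The surfaces with one band are parametrized, up to finite symmetry, by the integer points of finitely many rational cones of dimension $d$. The coordinates are the lengths of the vertical saddle connections and the twist. The number of these surfaces of area at most $A$ is therefore asymptotic to a positive constant times $A^d$. The same is true of all integral surfaces, with the constant given by the Masur--Veech volume. This determines the density.

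\begin{lemma}\label{density}
Let $\tau$ be a connected track with a cusp, and let $w_0\in W(\tau)$ have no connection. Then every component of $\partial B$ has a cusp, and $d(\tau)\ge2$. Moreover, there is $\kappa>0$ such that, for every box $\Pi$ in a neighbourhood of $w_0$, the proportion of connected weights among the integer points of $L\Pi$ tends to $\kappa$.
\end{lemma}

\begin{proof}
A boundary component without cusps would be bordered by a cylinder of closed leaves. The other end of the maximal such cylinder would contain a connection. If $d(\tau)=1$, then $w_0$ would be proportional to an integer weight, and all separatrices would be connections. This proves the first assertion.

Close up each boundary component with $k$ cusps by gluing its sides into a star with $k$ rays. We obtain a closed oriented surface with a measured foliation. The singular points are the centres of the stars. The foliation has no saddle connections, so it is minimal.

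Closing up a long piece of a leaf and resolving self-intersections gives a simple closed transversal $\beta$. Take a flat cylinder of height one with horizontal core $\beta$, and glue its boundary according to the first return of the leaves to $\beta$. The result is a flat surface $q_0$ whose vertical foliation is isomorphic to ours. It consists of one horizontal cylinder. Perturb its horizontal parameters to rational values, clear denominators, and rotate by $\pi/2$. This gives an integral surface with a single vertical band, so Lemma \ref{dgzz} applies to the component of $q_0$.

For $q$ near $q_0$ in the stratum, the same stars and ties cut $q$ into the bands of $\tau$. Denote their widths by $w(q)$. The ties, extended along the stars to the singular points, cut the surface into discs. Hence the widths and the horizontal periods of $q$ are integer linear combinations of each other.

The complex dimension of the stratum is $-\chi(B)+1$ in the orientable case and $-\chi(B)$ otherwise. By (\ref{dim}) it equals $d(\tau)$. So we may use $w$ as the horizontal half of the period coordinates, with its usual integer lattice.

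For an integral $q$, the vertical bands of squares correspond to the components of the curve system defined by $w(q)$. Their number does not depend on the vertical periods. Apply Lemma \ref{dgzz} to the product of $\Pi$ and a small box of vertical periods.
\end{proof}

\begin{cor}\label{count}
Let $\tau$ be free. Let $f$ be a homogeneous piecewise linear function on $W(\tau)$ with $c|w|\le f(w)\le C|w|$. Then the number of connected weights with $f(w)\le L$, divided by $L^{d(\tau)}$, has a finite positive limit.
\end{cor}

\begin{proof}
Lemma \ref{density} gives a locally constant density $\kappa(w)\in(0,1]$ on an open set of full measure. A bounded part of the complement is covered by finitely many boxes of arbitrarily small total volume, so its contribution is negligible. The limit is $\int_{f\le1}\kappa(w)\,dw$.
\end{proof}

\section{Proof of Theorem 1}

Let $Z$ be the set (\ref{Z}). Its dimension is bounded by Lemma \ref{dimZ}. Let $X\notin Z$. Then $\delta(X')\ge\delta>0$ for all $X'$ in a compact neighbourhood of $X$. Take $T$ and $\varepsilon$ from Lemma \ref{shadow}.

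Call a track of $\mathcal F_T$ {\it admissible} if at least one of its curves is isotopic to a geodesic of $X$. By Lemmas \ref{family}(c) and \ref{shadow}, all its curves are then isotopic to simple closed geodesics. So the simple closed geodesics of $X$ correspond bijectively to the connected weights on the admissible tracks.

Lemma \ref{shadow}, applied from $X$ to a nearby $X'$ and from $X'$ to $X$, shows that the same isotopy classes are realized on both surfaces. Thus the set of these classes is constant on each component of $\M\setminus Z$.

If all admissible tracks are circles, there are finitely many simple closed geodesics. Otherwise let $\tau$ be a free admissible track. Let $N_\tau(L)$ be the number of its geodesics of length at most $L$.

Fix $\eta>0$. The geodesics cross the edges at angles at least $c$, and their segments between crossings have length at least $c$. By Lemma \ref{basic}(b), for large $T'$ the $T'$-word around a segment determines its length up to a factor $1+\eta$. Cut $\tau$ to depth $T'+2$. On each of the resulting cones, the number of occurrences of any $T'$-word is linear in the weight. Hence there is a function $f$ as in Corollary \ref{count} such that
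$$
(1+\eta)^{-1}f(w)\le\ell(w)\le(1+\eta)f(w)
$$
for every connected weight $w$, where $\ell(w)$ is the length of its geodesic.

By that corollary, the upper and lower limits of $N_\tau(L)/L^{d(\tau)}$ are finite and positive, and their ratio is at most $(1+\eta)^{2d(\tau)}$. Since $\eta$ is arbitrary, the limit exists.

Summing over the admissible tracks gives the asymptotic, with $d(X)$ equal to the largest of their dimensions. We have $d(X)\ge2$ by Lemma \ref{density}. Each cone $W(\tau)$ embeds in the space of measured laminations of $S\setminus V$, so $d(X)\le6g-6+2n$. \qed

\begin{cor}\label{small}
If all total angles of $X$ are less than $\pi$ and $6g-6+2n>0$, then $X\notin Z$ and $d(X)=6g-6+2n$.
\end{cor}

\begin{proof}
A geodesic which passes close enough to a vertex of angle less than $\pi$ crosses itself, as in \cite{BS}. The required distance is locally uniform in $X$, so $X\notin Z$. By \cite[Theorem 4.1]{TWZ}, every essential simple closed curve is isotopic to a geodesic. Its length is comparable to its number of crossings, both on $X$ and on a complete hyperbolic surface with cusps at $V$. So the exponent is the one in \cite{Mi}.
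\end{proof}

\section{Proof of Theorem 2}

Now $S$ is a sphere and $X\in\M$ is arbitrary. Let $\tau$ be a connected track with cusps which has a weight without connections. Its complementary regions in $S$ are discs $R$ with $k_R\ge1$ cusps. Call $R$ a {\it monogon} if $k_R=1$ and a {\it bigon} if $k_R=2$.

Euler's formula gives $\sum_R(2-k_R)=4$. Hence there are at least four monogons, and in particular $\tau$ is not orientable. From (\ref{dim}) we get
\begin{equation}\label{euler}
d(\tau)=\frac12\sum_Rk_R=\sum_R(3-k_R)-6 .
\end{equation}

\begin{lemma}\label{monogon}
For every $X$ and $\varepsilon>0$ the following holds for large $T$. Let a geodesic $\gamma$ be a curve of a free track of $\mathcal F_T$. Then each monogon of the track is represented by a locally convex disc $R$, bounded by an arc of $\gamma$ and a segment of an edge, whose interior is disjoint from $\gamma$. Inside $R$, this segment is at distance greater than $1$ from the vertices, and
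\begin{equation}\label{GB}
\Big|\sum_{p\in R\cap V}\omega_p-\pi-\area R\Big|<\varepsilon .
\end{equation}
The vertices in $R$ form a heavy set.
\end{lemma}

\begin{proof}
Represent each band by the strip between its outermost arcs of $\gamma$, and move each cusp to a neighbouring crossing with an edge. A monogon becomes a disc $R$ of the stated form. It has two corners, each of angle less than $\pi$.

By Lemma \ref{family}(c), the two arcs of $\gamma$ at the cusp have a common $T$-word. So $R$ begins with a strip of length at least $cT-C$ which contains no vertex. By Lemma \ref{basic}(b), the sum of the two corner angles tends to $\pi$ as $T\to\infty$, uniformly in $\gamma$. The Gauss--Bonnet theorem gives (\ref{GB}).

There are finitely many sets of vertices. We may therefore decrease $\varepsilon$ so that every set of total curvature greater than $\pi-\varepsilon$ is heavy.
\end{proof}

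{\it Parts} (a) {\it and} (b). Fix $T$ as in Lemma \ref{monogon}. All but finitely many simple closed geodesics are curves of free tracks of $\mathcal F_T$. If a free track $\tau$ has a geodesic among its curves, then its $m\ge4$ monogons give $m$ disjoint heavy sets. This proves (a).

By Lemma \ref{family}(d), each bigon contains one of the $b$ remaining vertices. So (\ref{euler}) gives $d(\tau)\le2m+b-6\le D$. By Lemma \ref{basic}(a), the track contributes $O(L^{d(\tau)})$ geodesics of length at most $L$.

Finally, assign the value $2$ to each vertex with $\theta_p\le\pi$ and the value $1$ to the others. Every heavy set has total value at least $2$. Hence $2m+b\le2n-n_+$, which proves (b).

\medskip
{\it Part} (c). Let $X_0$ be a doubly covered $n$-gon with $n_+$ right angles and all other angles acute. Call the $n_+$ vertices with right angles distinguished. By varying the angles of the polygon, we can approximate $X_0$ by surfaces with all total angles less than $\pi$. We can also approximate it by surfaces on which exactly the distinguished vertices have angles greater than $\pi$.

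Take a quadratic differential on the sphere which is regular and nonzero at the distinguished vertices, has simple poles at the other vertices, and has $n-n_+-4$ simple zeros. Choose a direction in which no leaf joins two of these points, or one of them to itself. It gives a minimal measured lamination $\Lambda$ on $S\setminus V$. Each distinguished vertex lies in its own bigon of $\Lambda$, each other vertex lies in its own monogon, and the remaining regions are triangles.

We claim that there are $T$, $\delta>0$ and a neighbourhood $U$ of $X_0$ with the following property. If $X\in U$ and all $T$-words of a simple closed geodesic of $X$ occur in $\Lambda$, then this geodesic is at distance at least $\delta$ from $V$.

Otherwise there are such geodesics $\gamma_j$ on surfaces $X_j\to X_0$, with $T_j\to\infty$, which approach a vertex $p$. Since they are simple, $p$ has angle $\pi$ on $X_0$, so it is distinguished. The two arcs of $\gamma_j$ issuing from its point nearest to $p$ then run side by side. Along any fixed length, the width of the strip between them tends to zero.

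For large $j$, this part of the strip meets no further vertex. Indeed, two almost parallel geodesics which pass very near a vertex of positive curvature, on opposite sides of it, cross just behind it. Passing to the limit, we find a leaf of $\Lambda$ whose itinerary comes from infinity, turns once around $p$, and returns along the same path. This leaf bounds a monogon around $p$. But $p$ lies in a bigon, and the claim follows.

Take $\varepsilon$ from Lemma \ref{shadow} for this $\delta$. Choose $X_1\in U$ with all angles less than $\pi$ and $|X_1-X_0|<\varepsilon/2$. By \cite[Theorem 4.1]{TWZ} and the claim, every essential simple closed curve whose $T$-words occur in $\Lambda$ is realized on $X_1$ at distance at least $\delta$ from $V$. By Lemma \ref{shadow}, it is realized on every $X$ with $|X-X_0|<\varepsilon/2$.

Represent $\Lambda$ by a weight on a subtrack of the track dual to the triangulation. Cut to depth $T+2$, and then along all connections. We obtain a connected track $\tau$ with the same complementary regions and the same $T$-words as $\Lambda$, together with a weight without connections. By (\ref{euler}), $d(\tau)=2n-6-n_+$. Lemmas \ref{density} and \ref{basic}(a) give
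$$
N(L,X)\ge cL^{2n-6-n_+}
$$
for large $L$, whenever $|X-X_0|<\varepsilon/2$.

Among these surfaces, take those outside $Z$ which have exactly $n_+$ angles greater than $\pi$ and the others less than $\pi$. They form a nonempty open set. On this set, part (b) and Theorem \ref{T1} give the required asymptotic. \qed

\section{Proof of Theorem 3}

We start from a surface with four vertices and replace one vertex by two nearby ones.

\medskip
1. {\it The initial surface.} Let $Y$ be the double of the quadrilateral with angles $\theta/2,\pi/4,\pi/4,\pi/4$ circumscribed about a circle. Here $\theta<\pi$ is close to $\pi$. Let $A$ be the vertex of total angle $\theta$. The surface has a nondegenerate limit as $\theta\to\pi$. So there is a small $r_0>0$, independent of $\theta$, such that the ball of radius $3r_0$ about $A$ is isometric to a ball in a cone.

As on a tetrahedron, the simple closed geodesics $\gamma_r$ of $Y$ are indexed by slopes $r\in\mathbb Q\cup\{\infty\}$. For bounded $r$, the length $\ell_r$ is comparable to the denominator of $r$, by Lemma \ref{basic}(a). Put $t_r=2\cosh(\ell_r/2)$.

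The geodesic $\gamma_r$ bounds a disc containing $A$ and one more vertex. Let $m_r\in\R/\theta\mathbb Z$ be the direction at $A$ of the segment which joins these two vertices in the disc. We use the following results of \cite[Sections 3, 5, 6 and 8]{TWZ}. The arc of $\gamma_r$ seen from $A$ develops into the line whose ends have directions $m_r+e_r$ and $m_r+\theta-e_r$, where
$$
e_r=\frac\theta2-\arctan\frac{\sin\frac\theta2\,\sinh\frac{\ell_r}2}{\cos\frac\pi4+\cos\frac\theta2\,\cosh\frac{\ell_r}2}.
$$
The {\it gaps} $I_r=(m_r-e_r,m_r+e_r)$ are disjoint and have total length $\theta$.

For fixed $\theta$ the formula gives $e_r\asymp1/t_r$. The cyclic order of the directions $m_r$ is determined by the itineraries of the segments. It is therefore the same as on a Euclidean regular tetrahedron, that is, the order of the slopes. So the irrational number $s$ determines a unique direction, which lies in the closure of no gap. Take this direction as $0$.

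\medskip
2. {\it The polyhedron.} The union of the gaps is dense, so we can choose $\varphi$ close to $\pi/4$ such that $2\varphi$ lies in a gap. Use polar coordinates in the Cayley--Klein model centred at $A$. Let $P$ and $Q$ be the points with directions $\varphi$ and $\varphi+\theta/2$ and with Euclidean radii
$$
\frac{\cos(\theta/2)}{\cos(\theta/2-\varphi)}\qquad\text{and}\qquad\frac{\cos(\theta/2)}{\cos\varphi}.
$$
Both lie on the line whose ends have directions $0$ and $\theta$.

The two congruent triangles $APQ$ form a digon $G$ around $A$. As $\theta\to\pi$ and $\varphi\to\pi/4$, its diameter tends to $0$ and both its angles tend to $\pi/2$. In particular, $G$ is convex. Remove $G$ and glue its two sides together into a segment, which we call the {\it seam}. We obtain a surface $X$ with five vertices. The curvatures $\omega_P$ and $\omega_Q$ are the angles of $G$, so they are close to $\pi/2$.

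The seam is the only geodesic from $P$ to $Q$ of length at most $r_0$. Indeed, any other would contain an arc which leaves $G$ and returns to it within the cone. This contradicts the convexity of the distance to $G$.

By Alexandrov's theorem, $X$ is a convex polyhedron or a doubly covered pentagon. In the second case, the reflection exchanging the two sheets would preserve the seam and extend to $Y$. It would permute the gaps and act on directions by $x\mapsto2\varphi-x$. This is impossible, since $2\varphi$ lies in a gap and $0$ does not.

\medskip
3. {\it Only finitely many simple closed geodesics cross the seam.} Apply Lemma \ref{monogon} to $X$. Neither $\{P\}$ nor $\{Q\}$ is heavy, so one of any four disjoint heavy sets is $\{P,Q\}$. Hence, apart from finitely many exceptions, each simple closed geodesic $\gamma$ gives a disc $R$ whose only vertices are $P$ and $Q$, with
\begin{equation}\label{smallarea}
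\area R<\omega_P+\omega_Q-\pi+\varepsilon .
\end{equation}
A shortest path from $P$ to $Q$ in $R$ is a geodesic disjoint from $\gamma$. Suppose $\gamma$ crosses the seam. Then this path is not the seam, so it is longer than $r_0$.

The disc $R$ contains no simple geodesic loop based at $P$. By the Gauss--Bonnet theorem, such a loop would enclose vertices of total curvature greater than $\pi$, whereas it can enclose only $Q$. Since $R$ is locally convex, its ball of radius $r_0$ about $P$ is therefore a ball in the cone of angle $\theta_P$, cut by disjoint chords. The chords are arcs of $\gamma$.

Each chord subtends an angle less than $\pi$. As $r_0$ is small, a chord which comes within $r_0/10$ of $P$ subtends more than $5\pi/6$. Since $\theta_P$ is close to $3\pi/2$, there is at most one such chord. So $R$ contains a sector of radius $r_0/10$ and angle $\pi/3$.

The area of this sector does not depend on $\theta$ or $\varphi$. We now fix $\theta$ close to $\pi$, $\varphi$ close to $\pi/4$, and $\varepsilon$ small, so that it exceeds the right side of (\ref{smallarea}). This gives a contradiction.

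It remains to find the geodesics of $X$ which avoid the seam. They are exactly the geodesics $\gamma_r$ of $Y$ which avoid $G$.

\medskip
4. {\it A criterion for avoiding $G$.} A geodesic which meets one of the triangles $APQ$ meets $AP$ or $AQ$. So, for large $\ell_r$, the geodesic $\gamma_r$ avoids $G$ exactly when $P$ and $Q$ lie on the same side as $A$ of the line in Step~1. This line has normal direction $m_r+\theta/2$ and Euclidean distance $\cos(\theta/2-e_r)$ from $A$. Let $\psi\in[0,\theta/2]$ be the distance from $m_r$ to $\varphi$ in $\R/\theta\mathbb Z$. The condition becomes
\begin{equation}\label{criterion}
\max\left\{\frac{\cos\psi}{\cos\varphi},\ \frac{\cos(\theta/2-\psi)}{\cos(\theta/2-\varphi)}\right\}<\frac{\cos(\theta/2-e_r)}{\cos(\theta/2)} .
\end{equation}

The left side has its only minimum, equal to $1$, at $\psi=\varphi$. Its one-sided derivatives there are close to $\pm1$. The right side is $1+e_r\tan(\theta/2)+O(e_r^2)$, and $\tan(\theta/2)$ is large. The equality $\psi=\varphi$ corresponds to the directions $0$ and $2\varphi$. The points $m_r$ do not accumulate at $2\varphi$, since it lies in a gap. Near $0$ we have $|\psi-\varphi|=|m_r|$. Thus, for all but finitely many $r$,
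\begin{equation}\label{sandwich}
|m_r|\le2e_r\ \Longrightarrow\ \gamma_r\cap G=\varnothing\ \Longrightarrow\ |m_r|\le Ce_r .
\end{equation}
In particular, the slopes of the geodesics which avoid $G$ can accumulate only at $s$.

\medskip
5. {\it Continued fractions.} Every non-integer rational $r$ is the mediant of two Farey neighbours $r',r''$, its {\it parents}. Call $r$ an {\it approximant} if $s$ lies between its parents. Up to finitely many initial terms, the approximants are the convergents and intermediate fractions of $s$.

Let $r^-$ be the other common neighbour of $r'$ and $r''$. The trace relation for a sphere with four holes \cite{Go}, in which the boundary traces have modulus at most $2$, gives
$$
|t_r-t_{r'}t_{r''}|\le t_{r^-}+8 .
$$
Call the interval between $r'$ and $r''$ {\it good} if $t_{r'},t_{r''}\ge8$ and $t_{r^-}\le\max(t_{r'},t_{r''})$. For a good interval,
\begin{equation}\label{trace}
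t_r\ge\tfrac12t_{r'}t_{r''},
\end{equation}
and both parts into which $r$ divides it are good. The $j$-th generation of mediants in it, $j\ge0$, consists of $2^j$ fractions, each with $t\ge4^jt_{r'}t_{r''}/2$. So the gaps whose slopes lie inside a good interval have total length $O(1/(t_{r'}t_{r''}))$.

The numbers $t_r$ tend to infinity along the approximants. Hence infinitely many approximants have a larger $t_r$ than both their parents. A late one of these bounds, together with one of its parents, a good interval containing $s$. We may restrict attention to fractions in this interval.

Let $r\to s$. Then both parents of $r$ tend to $s$, so $t_{r'},t_{r''}\to\infty$.

If $r$ is an approximant, then $s$ lies between $r$ and one parent, say $r''$. The gaps have full measure, so the distance from $0$ to $I_r$ is at most the total length of the gaps with slopes between $r$ and $r''$. This is $O(1/(t_rt_{r''}))=o(e_r)$. Thus eventually $|m_r|\le2e_r$.

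If $r$ is not an approximant, then one parent, say $r'$, lies between $r$ and $s$. The gap $I_{r'}$ then lies between $I_r$ and $0$. By (\ref{trace}),
$$
|m_r|\ge e_{r'}\ge c\,t_{r''}e_r ,
$$
so $|m_r|/e_r\to\infty$.

By (\ref{sandwich}), apart from finitely many exceptions, $\gamma_r$ avoids $G$ exactly when $r$ is an approximant. Together with Step~3, this proves the first assertion of the theorem.

For the golden ratio the denominators of the approximants are the Fibonacci numbers, so $N(L,X)\asymp\ln L$. For any $s$ the denominators increase strictly, so $N(L,X)=O(L)$. Now let the partial quotients of $s$ alternate between very long runs of ones and single very large terms. At the ends of the runs, the number of approximants with denominator at most $L$ is $L^{o(1)}$. Just after the large terms it is $L^{1-o(1)}$. This gives the lower limit $0$ and the upper limit $1$. \qed

\begin{thebibliography}{99}

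\bibitem{AP} A.~Akopyan, A.~Petrunin, Long geodesics on convex surfaces, {\it Math. Intelligencer} 40:3 (2018), 26--31.

\bibitem{Al} A.~D.~Alexandrov, {\it Intrinsic Geometry of Convex Surfaces}, Selected Works, Part II, Chapman \& Hall/CRC, 2006.

\bibitem{BiS} J.~S.~Birman, C.~Series, Geodesics with bounded intersection number on surfaces are sparsely distributed, {\it Topology} 24 (1985), 217--225.

\bibitem{Bo} A.~A.~Borisenko, A necessary and sufficient condition for the existence of simple closed geodesics on regular tetrahedra in spherical space, {\it Sb. Math.} 213:2 (2022), 161--172.

\bibitem{BS} A.~A.~Borisenko, D.~D.~Sukhorebska, Simple closed geodesics on regular tetrahedra in Lobachevsky space, {\it Sb. Math.} 211:5 (2020), 617--642; arXiv:1903.10777.

\bibitem{DGZZ} V.~Delecroix, \'E.~Goujard, P.~Zograf, A.~Zorich, Enumeration of meanders and Masur--Veech volumes, {\it Forum Math. Pi} 8 (2020), e4. See also Section 1 of arXiv:1612.08374, by the same authors.

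\bibitem{EPS} V.~Erlandsson, H.~Parlier, J.~Souto, Counting curves, and the stable length of currents, {\it J. Eur. Math. Soc.} 22 (2020), 1675--1702.

\bibitem{Ga} G.~Galperin, Convex polyhedra without simple closed geodesics, {\it Regul. Chaotic Dyn.} 8:1 (2003), 45--58.

\bibitem{Go} W.~M.~Goldman, Trace coordinates on Fricke spaces of some simple hyperbolic surfaces, in {\it Handbook of Teichm\"uller Theory}, Vol.~II, EMS, 2009, 611--684.

\bibitem{He} V.~He, Uniform lower bounds for simple closed curves on nonpositively curved surfaces, arXiv:2612.00276.

\bibitem{Mc} G.~McShane, Simple geodesics and a series constant over Teichm\"uller space, {\it Invent. Math.} 132 (1998), 607--632.

\bibitem{Mi} M.~Mirzakhani, Growth of the number of simple closed geodesics on hyperbolic surfaces, {\it Ann. of Math.} 168 (2008), 97--125.

\bibitem{PH} R.~C.~Penner, J.~L.~Harer, {\it Combinatorics of Train Tracks}, Ann. of Math. Studies 125, Princeton Univ. Press, 1992.

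\bibitem{Pr} V.~Yu.~Protasov, Closed geodesics on the surface of a simplex, {\it Sb. Math.} 198:2 (2007), 243--260.

\bibitem{Ri} I.~Rivin, Simple curves on surfaces, {\it Geom. Dedicata} 87 (2001), 345--360.

\bibitem{Su} D.~Sukhorebska, Simple closed geodesics on regular tetrahedra in spaces of constant curvature, arXiv:2212.02240.

\bibitem{TWZ} S.~P.~Tan, Y.~L.~Wong, Y.~Zhang, Generalizations of McShane's identity to hyperbolic cone-surfaces, {\it J. Differential Geom.} 72 (2006), 73--112. Numbering as in arXiv:math/0404226.

\bibitem{TWZ2} S.~P.~Tan, Y.~L.~Wong, Y.~Zhang, A survey of length series identities for surfaces, 3-manifolds and representation varieties, arXiv:math/0607107.

\end{thebibliography}

\end{document}
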